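\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\CC{\mathbb C}
\newcommand\EE{\mathbb E}
\newcommand\sA{\mathbb A}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\cF{\mathcal F}
\newcommand\fg{\mathfrak g}
\newcommand\fa{\mathfrak a}
\newcommand\eps{\varepsilon}
\newcommand\nil{\mathrm{nil}}
\newcommand\sml{\mathrm{sml}}
\newcommand\unf{\mathrm{unf}}

\begin{document}
\title{Monochromatic configurations of prescribed volume beyond simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

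\begin{abstract}
We prove that every finite coloring of $\RR^n$, $n\ge2$, has a color class containing an affine image, of any prescribed non-zero determinant, of every finite set with algebraic coordinates. In particular, some color class of the plane contains the vertices of a parallelogram of every area, which answers a question of Erd\H{o}s and Graham from 1979. We also prove density versions in $\RR^n$ and in lattices, and show by a six-point example that algebraicity cannot be dropped.

The proof has two steps. First, in a step resembling one of Bowen and Nevo, we replace averages over the non-amenable group $SL_2$ by F\o lner averages in an amenable equivalence relation lying over the Maharam extension of its boundary. Second, we show that over most points of the extension these averages are almost independent of the equivalence class. This allows us to compare any determinant with determinant zero, where Szemer\'edi's theorem applies.
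\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background: configurations of prescribed volume}

Gallai's theorem says that if $\RR^n$ is colored with finitely many colors, then every finite set $F\subset\RR^n$ has a monochromatic homothetic image $x+kF$ with $k>0$. The multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK78} is the corresponding density statement. In both results the factor $k$, and hence the volume of the image, is out of our control. We are concerned with fixing the volume in advance, at the price of allowing general linear maps.

\begin{defn}
A {\em copy of $F$ of determinant $\Delta$} is a set $x+MF$, where $x$ is a vector and $M$ is an $n\times n$ matrix with $\det M=\Delta$.
\end{defn}

\subsubsection{Simplices.}
Answering a question of Gurevich, Graham \cite{Gr80} proved that every finite coloring of the plane has a color class containing the vertices of a triangle of every area. He also proved the analogous result for simplices in $\RR^n$. Bj\"orklund and Fish \cite{BF24} showed that the volumes of the simplices spanned by a dense subset of $\ZZ^n$ include all multiples of some integer. Their work was refined in \cite{FS24,BCF25}. See \cite{BK26} for recent work on triangles of unit area in measurable sets. The vertices of a simplex satisfy no affine relation, so they can be moved one at a time.

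\subsubsection{Larger configurations.}
Erd\H{o}s and Graham \cite{EG79} asked whether Graham's theorem remains true for rectangles, or at least for parallelograms. Kova\v{c} \cite{Ko23} gave a negative answer for rectangles. For parallelograms he found two strong restrictions. Given finitely many directions and $\eps>0$, there is a finite coloring in which no monochromatic parallelogram of area $1$ has a side in one of these directions, or has all its angles larger than $\eps$. He left the question for parallelograms open, and we know of no later solution.

\subsection{From the special linear group to an amenable equivalence relation}

To find a copy of determinant $1$, one would like to average over $SL_2$, which has no F\o lner sets. Passing to the amenable subgroup of triangular matrices is ruled out by Kova\v{c}'s colorings.

Bowen and Nevo \cite{BN11} overcame the same obstacle in their work on pointwise ergodic theorems. They let the group act on a boundary and form the Maharam extension of this action. The extension carries an amenable equivalence relation, along whose F\o lner sets the classical methods apply. They prove convergence at almost every point of the extension, identify the limit, and then integrate over the extension. Our argument has a similar outline, though it uses none of their theorems.

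The boundary of $SL_2(\RR)$ is the projective line, and its Maharam extension is the punctured plane modulo sign. A matrix with columns $(u,v)$ lies over the point $u$. The matrices over $u$ with a given determinant form a horocycle $\{(u,v+tu)\}_t$. Horocycles are the classes of an amenable equivalence relation, and we count copies of $F$ along F\o lner sets in these classes.

In \cite{BN11} the limit is identified by means of weak mixing and the stable type of the boundary. Our averages are multilinear, and this step needs a different argument. We show that for most $u$ the average is almost independent of $v$, and so in particular of $\det(u,v)$. When $v=0$ the copies lie on a line, and Szemer\'edi's theorem provides many of them.

Shearing along a well-chosen direction is also the mechanism in the work on simplices \cite{BF24,BCF25}, where the spectral theorem suffices. For general configurations we use the structure theory of Green, Tao and Ziegler \cite{GT10,GT12,GTZ12}.

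\subsection{Statement of the main results}

Call $A\subset\RR^n$ {\em large} if there is $\delta>0$ such that every finite set $W\subset\RR^n$ has a translate with at least $\delta|W|$ points in $A$.

\begin{thm}\label{thm:main}
Let $n\ge2$ and let $A\subset\RR^n$ be large. Then $A$ contains a copy of $F$ of determinant $\Delta$, for every finite $F\subset\RR^n$ with algebraic coordinates and every real $\Delta\ne0$.
\end{thm}

Every finite coloring has a large color class, and every measurable set of positive upper Banach density is large (see \S\ref{sec:real}). Taking $F=\{0,1\}^n$ we obtain:

\begin{cor}
For $n\ge2$, every finite coloring of $\RR^n$ has a color class containing the vertices of a parallelepiped of every positive volume. Every measurable subset of $\RR^n$ of positive upper Banach density has the same property.
\end{cor}

The theorem applies equally to grids and to regular polygons. We deduce it from a finite statement. Let $K$ be a number field of degree $d$, with ring of integers $\cO$. Fix a $\ZZ$-basis of $\cO$, and let $|\cdot|$ be the supremum norm of the coordinates in this basis. Let $\cO[H]$ be the set of elements all of whose coordinates lie in $\{1,\dots,\lfloor H\rfloor\}$.

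\begin{thm}\label{thm:lattice}
For every $n\ge2$, finite $F\subset\cO^n$ and $\delta>0$ there is an integer $Q\ge1$ with the following property. Let $H\ge Q$ be an integer, and let $A\subset\cO[H]^n$ satisfy $|A|\ge\delta H^{dn}$. Then for every $D\in Q\cO$ with $|D|\le H^2/Q$, the set $A$ contains a copy $x+MF$, where $M$ has entries in $\cO$ and $\det M=D$.
\end{thm}

\subsection{About the hypotheses}

Theorem \ref{thm:main} fails for $n=1$, as one sees by coloring $x$ with the parity of $\lfloor x\rfloor$. The hypothesis on the coordinates cannot be omitted either.

\begin{prop}\label{prop:hexagon}
Let $\tau\in\RR$ be transcendental. There is a $6$-coloring of the plane with no monochromatic copy of determinant $1$ of
$$F_\tau=\{(1,0),(\tau,0),(\tau,1),(1,\tau),(0,\tau),(0,1)\}.$$
\end{prop}

Finally, no single boundary point can do the work of the average over the extension. If $u$ is horizontal, the alternating sum of the function $x_1x_2$ over the parallelogram with sides $u,v$ equals $\det(u,v)$. Hence a fine enough coloring by $x_1x_2 \bmod 2$ excludes all such parallelograms of area $1$. This is the mechanism behind Kova\v{c}'s restriction on directions.

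Our proof uses an ultrafilter and gives no explicit bound on $Q$.

\subsection{Organization of the paper}

In \S\ref{sec:relation} we state an ergodic theorem for the horocycle relation, and reduce it to the case of nilsequences by means of a maximal inequality. In \S\ref{sec:limit} we treat nilsequences. In \S\ref{sec:copies} we deduce Theorems \ref{thm:lattice} and \ref{thm:main}. In \S\ref{sec:hexagon} we prove Proposition \ref{prop:hexagon}.

\section{An ergodic theorem for the horocycle relation}\label{sec:relation}

\subsection{Definition of the averages}

Put $V=\cO^2\cong\ZZ^N$, where $N=2d$, and $V[B]=\cO[B]^2$. Fix a set
$$F=\{(a_i,b_i):1\le i\le m\}\subset V$$
of $m\ge2$ distinct points, and put $r=2^{m-1}$. Implied constants may depend on $K$ and $F$. The symbol $\EE$ denotes an average over a finite set.

The {\em horocycle relation} on $V\times V$ has the classes $\{(u,v+tu):t\in\cO\}$. We average over a class by taking $t=t_1+\dots+t_m$, with the $t_i$ independent and uniform in $\cO[L]$. We write $\EE_t$ for this average, which is asymptotically invariant as $L\to\infty$.

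For a prime $P$ let $Z=V/PV$, and identify $Z$ with $V[P]$ as a set. For $f_1,\dots,f_m:Z\to\RR$ and $u,v\in V$ define
\begin{equation}\label{eq:average}
\sA_L[f_1,\dots,f_m](u,v)=\EE_{x\in Z}\,\EE_{c\in\cO[L]}\,\EE_t\prod_{i=1}^m f_i\big(x+a_iu+(ca_i+b_i)(v+tu)\big).
\end{equation}
We write $\sA_L[f]$ when all the $f_i$ equal $f$. With $w=v+tu$, the points in (\ref{eq:average}) form the copy $x+MF$, where $M$ has columns $u+cw$ and $w$. Thus $\det M=\det(u,v)$. The extra shear $c$ serves to put $F$ in general position with respect to the horocycle.

Recall the Gowers norms of a real function on $Z$:
$$\|f\|_{U^k}^{2^k}=\EE_{x,y_1,\dots,y_k\in Z}\prod_{\omega\in\{0,1\}^k}f\Big(x+\sum_i\omega_iy_i\Big).$$

Fix primes $P_j\to\infty$, put $Z_j=V/P_jV$, and fix a non-principal ultrafilter $\cU$ on the indices $j$. Assertions involving $j$ are understood to hold for a set of indices belonging to $\cU$.

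A {\em nilmanifold} is a quotient $G/\Gamma$ of a connected, simply connected nilpotent Lie group by a lattice. The lattice determines a rational structure on the Lie algebra $\fg$. We equip $G/\Gamma$ with a Riemannian metric and with its invariant probability measure. A map $g:\ZZ^n\to G$ is {\em polynomial of degree at most $k$} if $\log g$ is.

\begin{defn}
Functions $f_j:Z_j\to[0,1]$ form a {\em nil-family} if there are a nilmanifold $G/\Gamma$, a Lipschitz function $\Phi:G/\Gamma\to[0,1]$, and polynomial maps $g_j:V\to G$ of bounded degree, such that $f_j(x)=\Phi(g_j(x)\Gamma)$ for $x\in V[P_j]$.
\end{defn}

\subsection{Statement of the ergodic theorem}

\begin{thm}\label{thm:ergodic}
Let $f_j:Z_j\to[0,1]$ and $\eps>0$. There are positive integers $q,L$, a number $\rho\in(0,1)$, and real numbers $I_j$, such that for every $\kappa\in(0,\rho/q]$,
\begin{equation}\label{eq:ergodic}
\lim_{j\to\cU}\ \EE_{u\in qV[\kappa P_j]}\ \max_{v\in qV,\ |v|\le\rho P_j}\big|\sA_L[f_j](u,v)-I_j\big|\le\eps.
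\end{equation}
\end{thm}

As in the classical proofs of ergodic theorems, we need a class of good functions, an approximation by members of this class, and a maximal inequality. These are the next three results. The maximum is taken over the equivalence classes lying above $u$.

\begin{thm}[Good functions]\label{thm:good}
Let $(f_j)$ be a nil-family and $\eps>0$. There are $q$, $L_0$ and $I_j$ such that for every integer $L\ge L_0$ there is $\rho\in(0,1)$ for which (\ref{eq:ergodic}) holds for all $\kappa\in(0,\rho/q]$.
\end{thm}

\begin{thm}[Approximation]\label{thm:approx}
Let $f_j:Z_j\to[0,1]$ and $\eps>0$. Then $f_j=f_j^\nil+f_j^\sml+f_j^\unf$, where $(f_j^\nil)$ is a nil-family, $\EE|f_j^\sml|\le\eps$, $|f_j^\unf|\le1$, and $\lim_{j\to\cU}\|f_j^\unf\|_{U^r}=0$.
\end{thm}

\begin{thm}[Maximal inequality]\label{thm:maximal}
Let $P$ be sufficiently large in terms of $L$, and let $U\subset V$ be a non-empty set which injects into $Z$. Then for all $f_1,\dots,f_m:Z\to[-1,1]$ and every $i$,
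$$\EE_{u\in U}\max_{v\in V}\big|\sA_L[f_1,\dots,f_m](u,v)\big|^r\le\frac{2r^2}{L}+\Big(\frac{|Z|}{|U|}\Big)^{1/2}\|f_i\|_{U^r}.$$
\end{thm}

Theorem \ref{thm:good} is proved in \S\ref{sec:limit}.

\subsection{Approximation by nilsequences}

We use the non-irrational regularity lemma of Green and Tao \cite[Proposition 2.7]{GT10}, which rests on the inverse theorem of \cite{GTZ12}. It states the following. Given $r\ge2$, $\eps>0$ and an increasing function $\cF$, there is $M_0$ such that every $f:\{1,\dots,X\}\to[0,1]$ can be written as $f^\nil+f^\sml+f^\unf$, where for some $M\le M_0$:
\begin{enumerate}
\item $f^\nil$ is a polynomial nilsequence of degree at most $r-1$ and complexity at most $M$;
\item $\|f^\sml\|_{L^2[X]}\le\eps$, and both $f^\nil$ and $f^\nil+f^\sml$ take values in $[0,1]$;
\item $\|f^\unf\|_{U^r[X]}\le1/\cF(M)$.
\end{enumerate}
Here complexity at most $M$ restricts the nilmanifold to a finite list, and bounds the Lipschitz norm of the function on it by $M$.

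\begin{proof}[Proof of Theorem \ref{thm:approx}]
Suppress $j$ where possible. The affine map
$$\iota(x)=1+\sum_{l=1}^N(x_l-1)P^{l-1}$$
is a bijection from $V[P]$ onto $\{1,\dots,P^N\}$. We use it to regard $f_j$ as a function on an interval.

Let $\theta_j(M)$ be the infimum of $\|f^\unf\|_{U^r[P^N]}$ over all decompositions of $f_j$ satisfying (1) and (2), with $\eps/2$ in place of $\eps$. Set $\theta_j(M)=1$ if there are none, and let $\theta(M)=\lim_\cU\theta_j(M)$. Suppose that $\theta(M)>0$ for every integer $M$. Then the regularity lemma, applied with a function satisfying $\cF(M)\ge2/\theta(\lceil M\rceil)$, gives a contradiction, since $\lceil M\rceil$ takes finitely many values. So $\theta(M)=0$ for some $M$.

We may therefore choose decompositions with a fixed nilmanifold and with $\|f_j^\unf\|_{U^r[P^N]}\to0$ along $\cU$. By truncation, the Lipschitz functions on the nilmanifold may be taken to have values in $[0,1]$. They converge uniformly along $\cU$ to some $\Phi$. We replace them by $\Phi$ and absorb the error in $f_j^\sml$. Composing with $\iota$ then gives a nil-family.

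It remains to pass from the norm on the interval to the norm on $Z$. Let $h=f_j^\unf$, and partition $V[P]$ into boundedly many boxes $B$ of side at most $P/4$. Four points of $B$ satisfy $x+x'=y+y'$ in $Z$ if and only if their images under $\iota$ satisfy this equation in $\ZZ$. Hence $\|(h\circ\iota)1_B\|_{U^r(Z)}$ is comparable to $\|h1_{\iota B}\|_{U^r[P^N]}$.

The set $\iota B$ consists of those $n$ for which each of the $N$ fractional parts of $(n-1)/P^l$ lies in a given interval. By Fej\'er's theorem, its indicator is approximated in $L^1$, to any fixed accuracy, by a bounded trigonometric polynomial with boundedly many terms. Multiplication by a linear phase preserves the $U^r$ norm, and a bounded function which is small in $L^1$ is small in $U^r$. So $\|h1_{\iota B}\|_{U^r[P^N]}\to0$ along $\cU$. Summing over $B$ finishes the proof.
\end{proof}

\subsection{The maximal inequality}

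We use the standard consequence of $m-1$ applications of the Cauchy--Schwarz inequality. Suppose that $\phi_1,\dots,\phi_m$ are real functions of independent variables $t_2,\dots,t_m$, and that for $i\ge2$ the function $\phi_i$ is bounded by $1$ and does not depend on $t_i$. Then
\begin{equation}\label{eq:box}
\Big|\EE\prod_{i=1}^m\phi_i\Big|^{2^{m-1}}\le\EE\prod_{\omega\in\{0,1\}^{m-1}}\phi_1\big(t_2^{\omega_2},\dots,t_m^{\omega_m}\big),
\end{equation}
where $t_i^0,t_i^1$ are independent copies of $t_i$.

\begin{proof}[Proof of Theorem \ref{thm:maximal}]
We may assume $i=1$. Put $\beta_i=ca_i+b_i$. Since the points of $F$ are distinct, the $\beta_i$ are distinct for all but at most $m^2$ values of $c$. These values contribute at most $m^2/L\le r^2/L$. By convexity it is enough to treat the average $\sA_c(u,v)$ over $x$ and $t$ for each remaining $c$.

Replace $x$ by $x-\sum_l\beta_lt_lu$. The $i$-th factor becomes
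$$f_i\Big(x+a_iu+\beta_iv+\sum_l(\beta_i-\beta_l)t_lu\Big),$$
which does not depend on $t_i$. Apply (\ref{eq:box}) for fixed $x$ and $t_1$, and then Jensen's inequality. Translating $x$ once more removes the term $a_1u+\beta_1v$, and we obtain
\begin{equation}\label{eq:vfree}
|\sA_c(u,v)|^r\le\EE_{t^0,t^1}\Big|\EE_x\prod_{\omega}f_1(x+\lambda_\omega u)\Big|,\qquad \lambda_\omega=\sum_{l\ge2}(\beta_1-\beta_l)t_l^{\omega_l}.
\end{equation}
The right side does not involve $v$.

The $r$ elements $\lambda_\omega$ are distinct outside an event of probability at most $r^2/L$. Suppose they are distinct. For $P$ large, their differences act bijectively on $Z$. Hence for every $h:Z\to[-1,1]$,
$$\Big|\EE_{x,u\in Z}\prod_\omega h(x+\lambda_\omega u)\Big|\le\|h\|_{U^{r-1}}.$$
This is the generalized von Neumann inequality. It follows from the substitution used above and (\ref{eq:box}), after writing $u$ as a sum of $r$ independent uniform elements of $Z$. Apply it to $h_y(x)=f_1(x)f_1(x+y)$. Then
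$$\EE_{u\in Z}\Big|\EE_x\prod_\omega f_1(x+\lambda_\omega u)\Big|^2=\EE_{y}\,\EE_{x,u}\prod_\omega h_y(x+\lambda_\omega u)\le\EE_y\|h_y\|_{U^{r-1}}\le\|f_1\|_{U^r}^2 .$$
By the Cauchy--Schwarz inequality, the average over $u\in U$ of the absolute value in (\ref{eq:vfree}) is at most $(|Z|/|U|)^{1/2}\|f_1\|_{U^r}$. Adding the two exceptional contributions gives the theorem.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:ergodic}]
Decompose $f_j$ by Theorem \ref{thm:approx}, and apply Theorem \ref{thm:good} to $(f_j^\nil)$. Choose $L\ge L_0$ with $2r^2/L\le\eps^r$, and take the corresponding $\rho$.

By multilinearity, $\sA_L[f_j]-\sA_L[f_j^\nil]$ is a sum of $2m$ averages. In each of them one entry is $f_j^\sml$ or $f_j^\unf$, and the other entries take values in $[0,1]$. Each of the $m$ terms containing $f_j^\sml$ is at most $\EE|f_j^\sml|\le\eps$ in absolute value, for all $u,v$.

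For the other $m$ terms, apply Theorem \ref{thm:maximal} with $U=qV[\kappa P_j]$. For fixed $\kappa$ the ratio $|Z_j|/|U|$ is bounded. So, by Jensen's inequality, each of these terms contributes at most $\eps$ to the limit in (\ref{eq:ergodic}). That limit is therefore at most $(2m+1)\eps$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\section{Identification of the limit}\label{sec:limit}

In this section we prove Theorem \ref{thm:good}. We use the equidistribution theorem of Green and Tao \cite[Theorem 8.6]{GT12}, in the case of equal side lengths (see also the erratum to that paper).

\begin{thm}[Green--Tao]\label{thm:GT}
Fix a nilmanifold $G/\Gamma$, integers $n,k$, and numbers $C_0,\eps>0$. There are a constant $C$ and a finite set $\Xi$ of non-zero rational linear functionals on $\fg$, each vanishing on $[\fg,\fg]$, with the following property. Let $g:\ZZ^n\to G$ be polynomial of degree at most $k$, and let $\Psi$ be a function on $G/\Gamma$ whose supremum and Lipschitz constant are at most $C_0$. Suppose that
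$$\Big|\EE_{y\in\{1,\dots,L\}^n}\Psi(g(y)\Gamma)-\int\Psi\Big|>\eps.$$
Then there is $\eta\in\Xi$ such that, for every $l\ge1$, every coefficient of degree $l$ of the polynomial $\eta(\log g)$ lies within $CL^{-l}$ of an integer.
\end{thm}

In \cite{GT12} the coefficients are taken in the binomial basis. Passing to monomials only multiplies $\eta$ by a bounded integer.

\subsection{Factorization}

Let ${}^*\RR$ be the ultrapower of $\RR$ along $\cU$. We regard a sequence of real polynomials of bounded degree as a single polynomial with coefficients in ${}^*\RR$.

Let $\mathbb D\subset{}^*\RR$ consist of the classes of sequences of rationals having a common denominator. For $l\ge0$, let $S_l$ consist of the classes of sequences which are $O(P_j^{-l})$. These are $\QQ$-subspaces. Choose $\QQ$-subspaces $R_l$ with
$${}^*\RR=(\mathbb D+S_l)\oplus R_l .$$
Note that $R_0=0$.

A polynomial is {\em smooth}, {\em pure} or {\em rational} if for every $l$ its coefficients of degree $l$ lie in $S_l$, $R_l$ or $\mathbb D$ respectively. Each of the three classes is a $\QQ$-vector space, and is preserved by homogeneous linear substitutions with rational coefficients. Every polynomial is a sum of one from each class. A polynomial map into $G$ is called smooth, pure or rational if the coordinates of its logarithm in a rational basis are. This does not depend on the basis.

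The next lemma is a variant of the factorization theorems of \cite{GT12,GTZ12}. Its advantage is that purity is a linear condition on $\log h$.

\begin{lem}\label{lem:factor}
Every sequence $g_j:V\to G$ of polynomial maps of bounded degree can be written as $g_j=\varphi_jh_j\gamma_j$, where $\varphi$ is smooth, $h$ is pure and $\gamma$ is rational.
\end{lem}

\begin{proof}
Let $G_i$ be the lower central series. Its Lie algebras $\fg_i$ are rational. Suppose that $g=\varphi h\gamma\exp(p)$, where $\varphi,h,\gamma$ are of the required types and $p$ is a polynomial with values in $\fg_i$. For $i=1$ this holds with $\varphi=h=\gamma=1$.

Using a rational basis of $\fg_i$, split $p$ into smooth, pure and rational parts with values in $\fg_i$. Add these to $\log\varphi$, $\log h$ and $\log\gamma$ respectively. Since $G_i$ is central modulo $G_{i+1}$, the new product agrees with $g$ modulo $G_{i+1}$. The new error is polynomial of bounded degree, by the Baker--Campbell--Hausdorff formula. The process ends because $G$ is nilpotent.
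\end{proof}

\begin{lem}\label{lem:weyl}
Let $\theta=(\theta_j)$ be a non-zero pure polynomial on $V$. Fix an integer $q\ge1$ and $\kappa>0$. If $u$ is uniform in $qV[\kappa P_j]$, then the law of $\theta_j(u)\bmod 1$ converges along $\cU$ to Lebesgue measure.
\end{lem}

\begin{proof}
Suppose not. Apply Theorem \ref{thm:GT} on $\RR/\ZZ$ to $y\mapsto\theta_j(qy)$, with side length $\lfloor\kappa P_j\rfloor$. Along $\cU$ the functional it provides is constant. We conclude that for every $l\ge1$, the coefficients of $\theta$ of degree $l$ lie in $\mathbb D+S_l$. They also lie in $R_l$, so they vanish. The constant term vanishes because $R_0=0$. This contradicts $\theta\ne0$.
\end{proof}

\subsection{Polynomial relations are detected on lines}

The coordinates of $\det(u,v)$ are polynomials which vanish whenever $u$ is a multiple of $v$. The following lemma shows that no non-zero polynomial of this kind can be assembled from the individual points of a copy of $F$. Over $\CC$ it is the classical fact that powers of the forms $au+bv$ span only the top component in the Cauchy decomposition.

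\begin{lem}\label{lem:lines}
Let $p_1,\dots,p_m$ be polynomials on $V$ with coefficients in a $\QQ$-vector space, and let
$$p(x,u,v)=\sum_{i=1}^mp_i(x+a_iu+b_iv).$$
If $p(su,cu,u)$ is the zero polynomial in $(s,c,u)\in\cO\times\cO\times V$, then $p=0$.
\end{lem}

\begin{proof}
By applying linear functionals, we may assume that the coefficients are rational. We then extend scalars to $\CC$. We have $\cO\otimes\CC=\prod_\sigma\CC$ and $V\otimes\CC=\prod_\sigma\CC^2$, where $\sigma$ runs over the embeddings of $K$ in $\CC$.

Powers of linear forms span the polynomials on $\CC^2$. So the polynomials on $V\otimes\CC$ have a basis consisting of products
$$\pi(y)=\prod_\sigma\xi_\sigma(y_\sigma)^{k_\sigma},$$
where the non-zero linear forms $\xi_\sigma$ and the exponents $k_\sigma$ depend on $\pi$. Write $p_i=\sum_\pi\lambda_{i\pi}\pi$. Then
$$p(su,cu,u)=\sum_\pi\pi(u)\sum_i\lambda_{i\pi}\prod_\sigma\big(s_\sigma+\sigma(a_i)c_\sigma+\sigma(b_i)\big)^{k_\sigma}.$$
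The $\pi$ are linearly independent, so each inner sum vanishes identically in the variables $s_\sigma,c_\sigma$.

In the sum belonging to $\pi$, substitute $s_\sigma=\xi_\sigma(x_\sigma)/\xi_\sigma(v_\sigma)$ and $c_\sigma=\xi_\sigma(u_\sigma)/\xi_\sigma(v_\sigma)$, and multiply by $\pi(v)$. This gives
$$\sum_i\lambda_{i\pi}\,\pi(x+a_iu+b_iv)=0$$
for generic $(x,u,v)$, and hence identically. Summing over $\pi$ gives $p=0$.
\end{proof}

\subsection{Equidistribution over most points of the extension}

\begin{proof}[Proof of Theorem \ref{thm:good}]
Let $f_j(x)=\Phi(g_j(x)\Gamma)$, and factor $g=\varphi h\gamma$ by Lemma \ref{lem:factor}. We suppress $j$. The constants $C_0,C_1,C_2$ below may depend on the nil-family, but not on $j,L,\rho$ or $\kappa$.

\medskip\noindent{\bf Step 1. The smooth and rational factors.}
Choose a rational basis of $\fg$ whose integer span $\Lambda$ satisfies $\exp\Lambda\subset\Gamma$. There is a fixed $q_0$ such that the coefficients of $\log\gamma$ lie in $q_0^{-1}\Lambda$.

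The map $(X,Y)\mapsto\log(\exp(-X)\exp(X+Y))$ is a polynomial with rational coefficients which vanishes at $Y=0$. So there is $q_1$ such that
$$\exp(X+Y)\Gamma=\exp(X)\Gamma\qquad\text{for }X\in q_0^{-1}\Lambda,\ Y\in q_1\Lambda.$$
Put $q=q_0q_1$. It follows that $\gamma(x)\Gamma$ depends only on $x\bmod qV$. It also follows that $\gamma(x)\Gamma=\zeta_x\Gamma$, with $\zeta_x$ in a fixed finite set $\Sigma$ of rational elements of $G$.

The group $\Gamma_1=\bigcap_{\zeta\in\Sigma}\zeta\Gamma\zeta^{-1}$ is a lattice commensurable with $\Gamma$. For $x\in V[P]$ define $\Phi_x:G/\Gamma_1\to[0,1]$ by
$$\Phi_x(z\Gamma_1)=\Phi(\varphi(x)z\zeta_x\Gamma).$$
By smoothness, $\varphi(x)$ stays in a fixed compact set, and $\log\varphi(x+y)-\log\varphi(x)=O(|y|/P)$ for $x,x+y\in V[P]$. Hence the functions $\Phi_x$ are uniformly Lipschitz. Moreover, if $y\in qV$ and $x,x+y\in V[P]$, then
\begin{equation}\label{eq:freeze}
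\big|f(x+y)-\Phi_x(h(x+y)\Gamma_1)\big|\le C_1|y|/P.
\end{equation}

\medskip\noindent{\bf Step 2. The candidate limit.}
Define
$$\mathbf h(x,u,v)=\big(h(x+a_iu+b_iv)\big)_{i=1}^m\in G^m .$$
Let $\fg'$ be the smallest rational Lie subalgebra of $\fg^m$ such that all coefficients of $\log\mathbf h$ lie in $\fg'_\QQ\otimes{}^*\RR$. Put $G'=\exp\fg'$, so that $\mathbf h$ takes its values in $G'$.

The nilmanifold $Y=G'/(G'\cap\Gamma_1^m)$ embeds in $(G/\Gamma_1)^m$. On it we have the functions $\Psi_x(z_1,\dots,z_m)=\prod_i\Phi_x(z_i)$, whose suprema and Lipschitz constants are bounded by some $C_0$. Define
$$I=\EE_{x\in V[P]}\int_Y\Psi_x .$$

Let $u,v\in qV$ with $|u|,|v|\le\rho P$, and write $w=v+tu$. The average (\ref{eq:average}) is unchanged if we replace $x$ by $x+sw$ and average over $s\in\cO[L]$. Its points are then $x+y_i$, where
$$y_i=sw+a_i(u+cw)+b_iw\in qV,\qquad |y_i|=O(L^2\rho P).$$
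For all but a proportion $O(L^2\rho)$ of the $x\in V[P]$, all these points lie in $V[P]$. By (\ref{eq:freeze}),
\begin{equation}\label{eq:reduced}
\Big|\sA_L[f](u,v)-\EE_{x\in V[P]}\,\EE_{s,c,t}\,\Psi_x\big(\mathbf h(x+sw,u+cw,w)\Gamma_1^m\big)\Big|\le C_2L^2\rho .
\end{equation}

For fixed $x,u,v$, the map
$$(s,c,t_1,\dots,t_m)\mapsto\mathbf h(x+sw,u+cw,w)$$
is a polynomial map $\ZZ^{d(m+2)}\to G'$ of bounded degree. Let $\Xi$ and $C$ be given by Theorem \ref{thm:GT} for $Y$, this degree, $C_0$ and $\eps$. They do not depend on $L$.

\medskip\noindent{\bf Step 3. Each obstruction has a coefficient depending only on $u$.}
Let $\eta\in\Xi$ and $p=\eta(\log\mathbf h)$. The kernel of $\eta$ is a proper rational subalgebra of $\fg'$. So $p\ne0$, by the minimality of $\fg'$.

Extend $\eta$ to a rational linear functional $(\eta_1,\dots,\eta_m)$ on $\fg^m$. Then
$$p(x,u,v)=\sum_ip_i(x+a_iu+b_iv),\qquad p_i=\eta_i(\log h).$$
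The $p_i$ are pure, and hence so is $p$. Let $l$ be the degree of $p$. We have $l\ge1$ because $R_0=0$. The homogeneous part $p^{(l)}$ of degree $l$ is a sum of the same form, with each $p_i$ replaced by its part of degree $l$.

Now
$$(x+sw,u+cw,w)=(x+sv,u+cv,v)+(stu,ctu,tu).$$
So the part of $p(x+sw,u+cw,w)$ which has degree $l$ in $t_1,\dots,t_m$ is
$$p^{(l)}(stu,ctu,tu).$$
This expression involves neither $x$ nor $v$. It is not the zero polynomial, as we see by setting $t=1$ and applying Lemma \ref{lem:lines}.

Consequently there is a non-constant monomial in the coordinates of $s,c,t_1,\dots,t_m$ whose coefficient in $p(x+sw,u+cw,w)$ is a non-zero polynomial $\theta_\eta(u)$ in $u$ alone. This polynomial is homogeneous of degree $l$, and its coefficients are rational combinations of those of $p^{(l)}$. Therefore $\theta_\eta$ is pure.

\medskip\noindent{\bf Step 4. Conclusion.}
Call $u$ {\em exceptional} if $\theta_\eta(u)$ lies within $C/L$ of an integer for some $\eta\in\Xi$. By Lemma \ref{lem:weyl}, for each fixed $\kappa$ the limiting proportion of exceptional $u\in qV[\kappa P]$ is at most $2C|\Xi|/L$.

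Suppose that $u$ is not exceptional. By Theorem \ref{thm:GT}, the inner average in (\ref{eq:reduced}) is within $\eps$ of $\int_Y\Psi_x$, for every $x$ and every $v$. For exceptional $u$ we use only that $\sA_L[f](u,v)$ and $I$ both lie in $[0,1]$. Thus the limit in (\ref{eq:ergodic}) is at most
$$\eps+C_2L^2\rho+2C|\Xi|/L .$$
Take $L_0=2C|\Xi|/\eps$. For $L\ge L_0$, choose $\rho\in(0,1)$ with $C_2L^2\rho\le\eps$. The limit is then at most $3\eps$, which proves the theorem after rescaling $\eps$.
\end{proof}

\section{Copies of prescribed determinant}\label{sec:copies}

\subsection{The class of determinant zero}

We use the theorem of Furstenberg and Katznelson \cite{FK78} in the following form. For every finite $E\subset\ZZ^n$ and $\delta>0$ there is $k_0$ such that every subset of $\{1,\dots,k_0\}^n$ of density at least $\delta$ contains a set $y+kE$ with $1\le k\le k_0$.

\begin{lem}\label{lem:zero}
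For every $\delta>0$ there are $\alpha>0$ and $k_0$, depending only on $\delta,m$ and $N$, with the following property. If $A\subset Z$ has density at least $\delta$, then for all $L$ and $q$, and all integers $B\ge k_0$,
$$\EE_{u\in qV[B]}\,\sA_L[1_A](u,0)\ge\alpha .$$
\end{lem}

\begin{proof}
Let $k_0$ correspond to the standard basis of $\ZZ^m$ and the density $\delta/2$. Let $z_1,\dots,z_m\in Z$. For a proportion at least $\delta/2$ of the $x\in Z$, the set
$$\Big\{y\in\{1,\dots,k_0\}^m:\ x+\sum_iy_iz_i\in A\Big\}$$
has density at least $\delta/2$. For each such $x$ there are $y$ and $k\le k_0$ such that $x+\sum_ly_lz_l+kz_i\in A$ for all $i$. Summing over the possible $y$ and $k$ gives
$$\sum_{k=1}^{k_0}\EE_x\prod_{i=1}^m1_A(x+kz_i)\ge\frac{\delta}{2k_0^m}.$$

Take $z_i=(a_i+(ca_i+b_i)t)u$ and average over $c$ and $t$. We find that
$$\sum_{k=1}^{k_0}\sA_L[1_A](ku,0)\ge\frac{\delta}{2k_0^m}\qquad\text{for every }u\in V.$$
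Now sum over $u\in qV[B/k_0]$. This set has at least $(B/2k_0)^N$ elements, and for each $k\le k_0$ the map $u\mapsto ku$ sends it injectively into $qV[B]$. The lemma follows, with $\alpha=\delta\,(2k_0^{m+1})^{-1}(2k_0)^{-N}$.
\end{proof}

\subsection{Classes of a given determinant}

\begin{lem}\label{lem:solve}
There is an integer $C\ge1$, depending only on $K$ and the chosen basis, with the following property. For every sufficiently large integer $B$, at least half of the $u\in V[B]$ satisfy: for every $D\in C!\,\cO$ there is $v\in V$ with
$$\det(u,v)=D,\qquad |v|\le C(B+|D|/B).$$
\end{lem}

\begin{proof}
Let $\fa$ be a non-zero ideal of norm $n$. Every non-zero $y\in\fa$ satisfies $n\le|N_{K/\QQ}(y)|=O(|y|^d)$. So distinct points of $\fa$ are at distance at least a constant times $n^{1/d}$. If $\fa$ meets $\cO[B]$, then $n=O(B^d)$, and a packing argument gives $|\fa\cap\cO[B]|=O(B^d/n)$.

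The sum of $n^{-2}$ over all non-zero ideals converges. Hence for $C$ large, at least three quarters of the $u=(u_1,u_2)\in V[B]$ generate an ideal $u_1\cO+u_2\cO$ of norm at most $C$. Such an ideal contains its norm, and therefore contains $D$. So $\det(u,v)=D$ has a solution $v\in V$.

Each embedding $\sigma$ is a non-zero real-linear function of the coordinates. So there is $C'$ such that, for large $B$, at least three quarters of the $u\in V[B]$ satisfy $|\sigma(u_1)|\ge B/C'$ for every $\sigma$. For such $u$, the vector $v^*=(0,D/u_1)\in K^2$ satisfies $\det(u,v^*)=D$ and $|v^*|=O(|D|/B)$.

If $u$ has both properties, then $v-v^*=\lambda u$ for some $\lambda\in K$. Subtracting from $v$ a suitable element of $\cO u$, we may assume that $|\lambda|\le1$. Then $|v|=O(B+|D|/B)$. It remains to enlarge $C$.
\end{proof}

\subsection{The lattice theorem}

\begin{proof}[Proof of Theorem \ref{thm:lattice} for $n=2$]
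We may enlarge $F$, so assume that $m\ge2$. Suppose that the theorem fails for $F$ and $\delta$. Taking $Q=j!$, we obtain integers $H_j\ge j!$, sets $A_j\subset V[H_j]$ of density at least $\delta$, and elements $D_j\in j!\,\cO$ with $|D_j|\le H_j^2/j!$, such that $A_j$ contains no copy $x+MF$ with $M$ integral and $\det M=D_j$.

Choose primes $P_j$ with $4H_j\le P_j\le8H_j$. Regard $A_j$ as a subset of $Z_j$, where its density is at least $8^{-N}\delta$. Let $\alpha$ be given by Lemma \ref{lem:zero} for this density.

Apply Theorem \ref{thm:ergodic} to $f_j=1_{A_j}$ with $\eps=\alpha/10$. Its conclusion persists when $\rho$ is decreased. So we may assume that whenever $|u|,|v|\le\rho P_j$, all the vectors
$$y_i=a_iu+(ca_i+b_i)(v+tu)$$
occurring in (\ref{eq:average}) satisfy $|y_i|\le P_j/4$. Let $C$ be as in Lemma \ref{lem:solve}, and put $\kappa=\rho/(2Cq)$ and $B_j=\lfloor\kappa P_j\rfloor$.

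Write $e_j(u)$ for the maximum in (\ref{eq:ergodic}). For a set of indices $j$ belonging to $\cU$, the mean of $e_j$ over $qV[B_j]$ is at most $\alpha/5$. Fix a sufficiently large $j$ in this set.

Taking $v=0$ and using Lemma \ref{lem:zero}, we get $I_j\ge4\alpha/5$. By Markov's inequality, $e_j(u)<\alpha/2$ for at least three fifths of the $u\in qV[B_j]$. So we can choose such a $u=qu'$ for which $u'$ also satisfies the conclusion of Lemma \ref{lem:solve}.

Since $j$ is large, $q^2C!$ divides $j!$. So there is $v'\in V$ with $\det(u',v')=D_j/q^2$, and the vector $v=qv'$ satisfies
$$\det(u,v)=D_j,\qquad |v|\le Cq\big(B_j+|D_j|/B_j\big)\le\rho P_j .$$
The last inequality holds because $CqB_j\le\rho P_j/2$ and $|D_j|/P_j^2\to0$. Therefore
$$\sA_L[1_{A_j}](u,v)\ge I_j-e_j(u)>0 .$$

Hence for some $x,c,t$ there are points $x_i\in A_j$ with $x_i\equiv x+y_i\bmod P_jV$. The vector $x_i-x_1-(y_i-y_1)$ lies in $P_jV$ and has norm at most $H_j+P_j/2<P_j$. So it is zero. Thus $A_j$ contains $(x_1-y_1)+MF$, where $M$ has columns $u+cw$ and $w$, with $w=v+tu$. Since $\det M=D_j$, this is a contradiction.
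\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lattice} for $n\ge3$]
Enlarge $F$ to a product $F_1\times F_2$, with $F_1\subset\cO^2$ and $F_2\subset\cO^{n-2}$. Let $k_0$ be given by the Furstenberg--Katznelson theorem for $F_2$ and the density $\delta/4$.

For $H$ large there is a translate $E$ of $\cO[k_0]^{n-2}$ such that $A$ has density at least $\delta/2$ in $V[H]\times E$. For a proportion at least $\delta/4$ of the $x\in V[H]$, the slice of $A$ above $x$ has density at least $\delta/4$ in $E$. Each such slice contains a set $y+kF_2$ with $1\le k\le k_0$.

There are boundedly many such sets in $E$. So we can find $y$, $k$, and a set $A'\subset V[H]$ of density at least $\delta'=\delta'(F,\delta)>0$, such that
$$A'\times(y+kF_2)\subset A.$$
Let $Q'$ be given by the planar case for $F_1$ and $\delta'$. Let $Q$ be a sufficiently large multiple of $Q'(k_0!)^{n-2}$. Then $A'$ contains a copy $x+M'F_1$ of determinant $D/k^{n-2}$. The block diagonal matrix $M=M'\oplus k\,\mathrm{Id}$ has determinant $D$, and $(x,y)+MF\subset A$.
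\end{proof}

\subsection{Colorings and dense subsets of Euclidean space}\label{sec:real}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a number field $K\subset\RR$ and an integer $k\ge1$ with $kF\subset\cO^n$. Let $\delta$ be as in the definition of largeness, and let $Q$ be given by Theorem \ref{thm:lattice} for $kF$ and $\delta$. Take $D=Q$, and take $H$ large enough for that theorem to apply.

Choose a real matrix $T$ with $\det T=\Delta/(Qk^n)$. Some translate $y+T\cO[H]^n$ has a proportion at least $\delta$ of its points in $A$. The corresponding subset of $\cO[H]^n$ contains a set $x+M(kF)$ with $\det M=Q$. Hence $A$ contains $y+Tx+(kTM)F$, and $\det(kTM)=\Delta$.
\end{proof}

It remains to justify the two examples of large sets given in the introduction. The discrete abelian group $\RR^n$ has a translation invariant mean. In a coloring with $k$ colors, some class $A$ has mean at least $1/k$. For finite $W$, the function $x\mapsto|A\cap(x+W)|$ then has mean at least $|W|/k$. It takes finitely many values, so one of them is at least $|W|/k$. Thus $A$ is large.

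If $A$ is measurable and has upper Banach density $\delta>0$, average the same function over large cubes in which the density of $A$ is close to $\delta$. This produces a translate of $W$ with at least $\delta|W|/2$ points in $A$.

\section{Configurations with transcendental coordinates}\label{sec:hexagon}

Colorings by the value of a quadratic form are the standard obstruction in Euclidean Ramsey theory \cite{EGMRSS}. We build the form from a derivation, and make no claim that this device is new.

\begin{proof}[Proof of Proposition \ref{prop:hexagon}]
Extend the derivation $d/d\tau$ of $\QQ(\tau)$ to a derivation $\partial$ of $\RR$, and let it act on $\RR^2$ coordinatewise. Define
$$\Theta(x)=\det(x,\partial x),\qquad \beta(x,y)=\det(x,\partial y)+\det(y,\partial x).$$
Since $\partial$ is additive,
$$\Theta(x+y+z)-\Theta(x+y)-\Theta(x+z)+\Theta(x)=\beta(y,z).$$
The Leibniz rule and $\partial\tau=1$ give
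$$\beta(u,\tau v)=\tau\beta(u,v)+\det(u,v),\qquad \beta(\tau u,v)=\tau\beta(u,v)-\det(u,v).$$
Subtracting, we obtain for all $x,u,v\in\RR^2$
\begin{multline*}
\Theta(x+u+\tau v)+\Theta(x+\tau u)+\Theta(x+v)\\
-\Theta(x+\tau u+v)-\Theta(x+u)-\Theta(x+\tau v)=2\det(u,v).
\end{multline*}
The six arguments are the points of $x+MF_\tau$, where $M$ has columns $u,v$.

Divide $\RR/4\ZZ$ into six half-open arcs of length $2/3$, and color $x$ by the arc containing $\Theta(x)$. For a monochromatic copy, the left side above lies in $(-2,2)+4\ZZ$. For a copy of determinant $1$ it equals $2$. So no copy has both properties.
\end{proof}

In the proof of Theorem \ref{thm:main}, the corresponding obstruction is excluded by Lemma \ref{lem:lines}. That lemma depends on the splitting of $\cO\otimes\CC$ into copies of $\CC$. We have not determined what happens for a general set with transcendental coordinates.

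\begin{question}
Which finite subsets of $\RR^2$ have a monochromatic copy of determinant $1$ in every finite coloring? Are polynomial identities such as the one above the only obstruction?
\end{question}

\end{document}
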